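\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm, mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor={blue},citecolor={blue}]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\s}{\mathfrak s}
\newcommand{\one}{\mathbf 1}

\title[Stein's inequality and symmetric contraction semigroups]{The vector-valued Stein inequality and \(R\)-analyticity of symmetric contraction semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
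We show that a complex Banach space \(X\) satisfies the vector-valued Stein inequality if and only if all symmetric contraction semigroups are \(R\)-analytic on \(L^p(X)\), \(1<p<\infty\), with an angle and a bound depending only on \(p\) and \(X\). This extends a theorem of van Neerven on four model families. For UMD spaces it solves a problem of Xu, and we obtain a bounded \(H^\infty\)-calculus of angle at most \(\arccos(1/\beta_{p,X})\). For the model families we identify the optimal dimension-free angle. We also disprove Pisier's conjecture on the unrandomised problem: for each \(r<2\) there are a space \(X\) of type \(r\) and a symmetric Markov semigroup which is not analytic on \(L^p(X)\).
\end{abstract}

\maketitle

\section{Introduction and main results}

A symmetric contraction semigroup extends to \(L^p(X)\) for every Banach space \(X\), but the regularity of the extension is governed by the geometry of \(X\). For the Walsh and Ornstein--Uhlenbeck operators this dependence is well understood. At angles below \(\pi/2\), and with dimension-free bounds, sectoriality is equivalent to \(K\)-convexity by Pisier's theorem \cite{Pisier}, and boundedness of the \(H^\infty\)-calculus is equivalent to the UMD property \cite{vN-OU}. Van Neerven \cite[Theorem~4.1]{vN} proved that \(R\)-sectoriality is equivalent to the Stein property, for these two families as well as for the Laplacian and the Poisson operator. He has since shown that the Stein property implies superreflexivity \cite{vN-SR} and is strictly weaker than UMD \cite{vN-UMD}.

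Less is known about general semigroups. Pisier \cite[Remark~1.8]{Pisier} observed that symmetric Markov semigroups are analytic on \(L^p(X)\) when \(X\) is superreflexive. The assertion that \(K\)-convexity suffices is known as Pisier's conjecture; see \cite{Arhancet} and \cite[Problem~11(i)]{Xu}. Hyt\"onen \cite{Hytonen} and Xu \cite{Xu} obtained an \(H^\infty\)-calculus of angle less than \(\pi/2\), and hence \(R\)-analyticity, when \(X\) is a complex interpolation space between a Hilbert space and a UMD space. Xu \cite[Problem~12]{Xu} asked whether symmetric diffusion semigroups are \(R\)-analytic for every UMD space. Optimal angles were found by Carbonaro and Dragi\v cevi\'c \cite{CD} for \(X=\mathbb C\) and by He \cite{He} for \(X=\ell^q\).

Our main result, Theorem~\ref{thm:main}, extends van Neerven's theorem from the four families to \emph{all} symmetric contraction semigroups, positive or not. One angle and one bound serve for the whole class, and the best \(R\)-bound on the negative axis is still the Stein constant. In particular, Xu's question has a positive answer. For UMD spaces, Theorem~\ref{thm:UMD} gives a bounded \(H^\infty\)-calculus of angle at most \(\arccos(1/\beta_{p,X})\), with no interpolation hypothesis.

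For the four families, \cite{vN} gives an unspecified angle below \(\pi/2\). Theorem~\ref{thm:angle} identifies the optimal one: the dimension-free angles of \(R\)-sectoriality and of sectoriality coincide. This also yields the optimal angle for the class of symmetric convolution semigroups on abelian groups. For an individual semigroup the two angles may differ (Proposition~\ref{prop:individual}). A paper on optimal angles is announced in \cite{vN-OU}; we have not seen it, and it may overlap with Theorem~\ref{thm:angle}.

Theorem~\ref{thm:main} says that uniform \(R\)-analyticity passes from the Walsh semigroups to all symmetric contraction semigroups. Theorem~\ref{thm:Pisier} shows that uniform analyticity does not. Pisier's conjecture is false, even for spaces of type arbitrarily close to \(2\) and convolution semigroups on compact groups.

We leave two questions open. We do not know whether, for general \(X\), the best angle in Theorem~\ref{thm:main} equals the best angle of sectoriality common to all symmetric contraction semigroups. Nor do we settle the question for non-symmetric semigroups in \cite[Problem~11(ii)]{Xu}.

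\smallskip
Section~\ref{sec:prelim} fixes notation and lists the results we quote. The main theorem is proved in Section~\ref{sec:main}, optimal angles are treated in Section~\ref{sec:angle}, and the counterexample occupies Section~\ref{sec:Pisier}, which can be read independently.

\section{\texorpdfstring{\(R\)}{R}-Boundedness and the Stein property}\label{sec:prelim}

Banach spaces are complex and non-zero, \(1<p<\infty\), and \((\varepsilon_j)\) is a Steinhaus sequence. The space \(\Rad_m(E)\) consists of the sums \(\sum_{j\le m}\varepsilon_jx_j\), \(x_j\in E\), with the \(L^2\)-norm. The \emph{\(R\)-bound} \(\cR(\mathscr T)\) of a set of operators on \(E\) is the supremum of the norms of the diagonal operators \(\sum\varepsilon_jx_j\mapsto\sum\varepsilon_jT_jx_j\) on \(\Rad_m(E)\), over all \(m\) and all \(T_j\in\mathscr T\). It suffices to consider distinct \(T_j\). The \(R\)-bound is subadditive for unions and sums, submultiplicative for products, and unchanged on passing to the strongly closed absolutely convex hull \cite[Section~8.1]{HNVW2}.

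The \emph{Stein constant} \(\s=\s_{p,X}\) is the supremum, over all finite filtrations of probability spaces, of the \(R\)-bound of the associated conditional expectations on \(L^p(X)\). The space \(X\) has the \emph{Stein property} if \(\s<\infty\); this does not depend on \(p\) \cite[Section~3]{vN}. The \emph{UMD constant} \(\beta_{p,X}\) is the supremum of the norms on \(L^p(X)\) of the transforms \(\sum_ka_k(\E_{\mathscr F_k}-\E_{\mathscr F_{k-1}})\) with complex \(|a_k|\le1\). UMD spaces have the Stein property \cite[Theorem~4.2.23]{HNVW1}.

A \emph{symmetric contraction semigroup} on a \(\sigma\)-finite measure space \((\Omega,\mu)\) is a \(C_0\)-semigroup \(T=(T_t)_{t\ge0}\) of self-adjoint operators on \(L^2(\Omega)\) which are contractive for the \(L^1\)- and \(L^\infty\)-norms. It is \emph{Markov} if the \(T_t\) are positive and preserve constants. Every symmetric contraction semigroup extends to a \(C_0\)-semigroup of contractions on \(L^p(\Omega;X)\), whose generator we denote by \(-A\).

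Put \(\Sigma_\rho=\{z\ne0:|\arg z|<\rho\}\) and \(R_A(\lambda)=\lambda(\lambda-A)^{-1}\). The angle \(\omega(A)\), respectively \(\omega_R(A)\), is the infimum of the \(\rho\in(0,\pi)\) such that the operators \(R_A(\lambda)\), \(\lambda\notin\overline{\Sigma_\rho}\), exist and form a bounded, respectively \(R\)-bounded, set. We call \(A\) \emph{\(R\)-sectorial} if such a \(\rho\) exists in the second case. For a family \(B=(B_d)_{d\ge1}\), the angles \(\omega(B)\) and \(\omega_R(B)\) are defined with bounds uniform in \(d\). For \(0<\theta\le\pi/2\), we have \(\omega_R(B)\le\pi/2-\theta\) if and only if the sets \(\{e^{-zB_d}:z\in\Sigma_{\theta'}\}\) are uniformly \(R\)-bounded for each \(\theta'<\theta\), and likewise for \(\omega(B)\) and boundedness \cite[Proposition~10.3.3 and Theorem~G.5.2]{HNVW2}.

We shall use the following results.
\begin{enumerate}[(A)]
\item\label{A} For \(A=-\Delta\) on \(L^p(\mathbb R;X)\) we have \(\cR(\{(I+sA)^{-1}:s>0\})=\s_{p,X}\), finite or not \cite[Corollary~4.5]{vN}.
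\item\label{B} Every space with the Stein property is superreflexive \cite[Theorem~2.1]{vN-SR}.
\item\label{C} Let \(Y\) be superreflexive and \(K\ge1\). There are \(r>1\) and \(C\) such that \(\|\sum_kx_k\|\le C(\sum_k\|x_k\|^r)^{1/r}\) for every finite sequence in \(Y\) which satisfies \(\|\sum_{k<l}a_kx_k\|\le K\|\sum_ka_kx_k\|\) for all \(l\) and all scalars \(a_k\) (James \cite{James}).
\end{enumerate}

\section{The Stein property and symmetric contraction semigroups}\label{sec:main}

\begin{theorem}[Stein's inequality and universal \(R\)-sectoriality]\label{thm:main}
For a complex Banach space \(X\) and \(1<p<\infty\), the following are equivalent:
\begin{enumerate}[\rm(1)]
\item \(X\) has the Stein property;
\item there are \(\rho<\pi/2\) and \(C<\infty\) such that, for every symmetric contraction semigroup, the operator \(A\) on \(L^p(\Omega;X)\) satisfies \(\sigma(A)\subseteq\overline{\Sigma_\rho}\) and
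\[
 \cR\bigl(\{\lambda(\lambda-A)^{-1}:\lambda\notin\overline{\Sigma_\rho}\}\bigr)\le C;
\]
\item for every symmetric contraction semigroup, \(A\) is \(R\)-sectorial on \(L^p(\Omega;X)\).
\end{enumerate}
Moreover, with suprema over all symmetric contraction semigroups,
\begin{equation}\label{eq:constant}
 \s_{p,X}=\sup_T\cR\bigl(\{T_t:t\ge0\}\bigr)=\sup_T\cR\bigl(\{(I+sA)^{-1}:s>0\}\bigr).
\end{equation}
\end{theorem}

The proofs in \cite{Pisier,vN-OU,vN} write the semigroup as an average of commuting projections, which is not possible in general. We keep the idea from \cite{vN-OU} of working with diagonal operators, but apply it to a dilation. Superreflexivity then forces cancellation in the alternating sums of the operators \(T_{kt}\).

\subsection{Transference from filtrations}

The first lemma is a form of Rota's dilation \cite{Rota}, which is used for related purposes in \cite{Stein,Hytonen,HLN}. We include the routine reduction to the Markov case.

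\begin{lemma}[Transference]\label{lem:Rota}
Let \(c_{jk}\), \(1\le j\le m\), \(0\le k\le n\), be scalars. Suppose that for all \(\sigma\)-algebras \(\mathscr G_0\supseteq\dots\supseteq\mathscr G_n\) on a probability space \(\Omega'\), the diagonal operator with entries \(\sum_kc_{jk}\E_{\mathscr G_k}\) has norm at most \(C\) on \(\Rad_m(L^p(\Omega';X))\). Then for every symmetric contraction semigroup and all \(0\le t_0\le\dots\le t_n\), the diagonal operator with entries \(\sum_kc_{jk}T_{t_k}\) has norm at most \(C\) on \(\Rad_m(L^p(\Omega;X))\).
\end{lemma}

\begin{proof}
By strong continuity we may assume that \(t_k=2\delta n_k\) with integers \(n_k\). Let \(\Pi\) run through the averaging projections associated with finite collections of disjoint sets of finite positive measure. These contractions tend strongly to \(I\) on \(L^p(\Omega;X)\), so we may replace \(T_\delta\) by \(\Pi T_\delta\Pi\) on the range of \(\Pi\). Thus we may assume that \(\Omega\) is a finite probability space and that \(T_\delta\) is a matrix \((b_{xy})\) with \(\mu_xb_{xy}=\mu_y\overline{b_{yx}}\) and \(\sum_y|b_{xy}|\le1\).

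Let \(\mathbb T\) be the unit circle with normalised Haar measure. On \(\Omega\times\mathbb T\) define
\[
 Ph(x,\zeta)=\sum_{y:\,b_{xy}\ne0}|b_{xy}|\,h(y,\zeta\sgn b_{xy})+\Bigl(1-\sum_y|b_{xy}|\Bigr)\int_{\mathbb T}h(x,\zeta')\dd\zeta'.
\]
This is a self-adjoint Markov operator, and the isometry \(Jf(x,\zeta)=\zeta f(x)\) satisfies \(PJ=JT_\delta\). Let \((Z_i)_{i\ge0}\) be the stationary Markov chain with transition operator \(P\), and let \(\mathscr G_k=\sigma(Z_i:i\ge n_k)\). By reversibility, \(\E_{\mathscr G_k}h(Z_0)=(P^{n_k}h)(Z_{n_k})\). Therefore
\[
 \E\bigl(\E_{\mathscr G_k}(Jf)(Z_0)\bigm|Z_0\bigr)=(P^{2n_k}Jf)(Z_0)=(JT_\delta^{2n_k}f)(Z_0).
\]
The map \(f\mapsto(Jf)(Z_0)\) is isometric and conditioning on \(Z_0\) is contractive, so the lemma follows.
\end{proof}

The lemma and the Laplace formula for the resolvent give
\begin{equation}\label{eq:real}
 \cR\bigl(\{(I+sA)^{-1}:s>0\}\bigr)\le\cR\bigl(\{T_t:t\ge0\}\bigr)\le\s.
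\end{equation}

\subsection{A resolvent criterion}

The next lemma is a variant of the criteria of Kato \cite{Kato} and Fackler \cite{Fackler}. It applies to any prescribed ray and needs only lacunary times.

\begin{lemma}[Polynomial criterion]\label{lem:ray}
Let \(\s<\infty\) and \(\lambda\ne0\). Suppose that a polynomial \(Q\) and numbers \(N>1\) and \(c<|Q(e^{-\lambda})|\) satisfy
\[
 \cR\bigl(\{Q(T_{tN^j}):j\in\mathbb Z\}\bigr)\le c
\]
for all \(t>0\) and all symmetric contraction semigroups. Then \(R_A\) exists and is \(R\)-bounded on an open sector containing the ray through \(\lambda\). The sector and the bound do not depend on the semigroup.
\end{lemma}

\begin{proof}
Write \(Q(e^{-\lambda})-Q(x)=(e^{-\lambda}-x)Q_1(x)\). Since
\[
 (\lambda-tA)\int_0^1e^{\lambda(s-1)}T_{ts}\dd s=T_t-e^{-\lambda},
\]
and all operators involved commute, \(\lambda-tA\) is invertible and
\[
 R_A(\lambda/t)=-\lambda\Bigl(\int_0^1e^{\lambda(s-1)}T_{ts}\dd s\Bigr)Q_1(T_t)\bigl(Q(e^{-\lambda})-Q(T_t)\bigr)^{-1}.
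\]
Let \(t\) range over \(t_0N^{\mathbb Z}\). The first two operator factors are \(R\)-bounded by \eqref{eq:real}. By the Neumann series, the last has \(R\)-bound at most \((|Q(e^{-\lambda})|-c)^{-1}\). Hence \(R_A\) has \(R\)-bound at most \(C_1\) on \((\lambda/t_0)N^{\mathbb Z}\), where \(C_1\ge1\) is independent of \(t_0\) and \(T\). The expansion
\[
 R_A(w\xi)=w\sum_{n\ge0}(1-w)^nR_A(\xi)^{n+1}
\]
gives the \(R\)-bound \(3C_1\) on the set of all \(w\xi\) with \(\xi\in(\lambda/t_0)N^{\mathbb Z}\) and \(|w-1|<1/(2C_1)\). These sets are open and invariant under multiplication by \(N^{\pm1}\). Finitely many of them cover the segment \([\lambda,N\lambda]\), and their union contains the required sector.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication (2)\(\Rightarrow\)(3) is trivial. Both (3)\(\Rightarrow\)(1) and \eqref{eq:constant} follow from \ref{A} and \eqref{eq:real}. Assume (1). By compactness of the set of directions, it is enough to verify the hypothesis of Lemma~\ref{lem:ray} at one point of each ray in the closed left half-plane. If \(\operatorname{Re}\lambda<0\), take \(Q(x)=x^n\) with \(|e^{-n\lambda}|>\s\).

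On the imaginary axis take \(\lambda=\pm i\pi\) and
\[
 Q(x)=\frac1{2n}\sum_{k=0}^{n-1}(x^{2k}-x^{2k+1}),\qquad\text{so that}\quad Q(e^{-\lambda})=1.
\]
We claim that \(\cR(\{Q(T_t):t>0\})\le\frac12\) for some \(n\) depending only on \(p\) and \(X\).

Fix \(t_1,\dots,t_m>0\). Let \((\mathscr G_t)\) be a decreasing family of \(\sigma\)-algebras on a probability space \(\Omega'\), indexed by the times \(kt_j\), \(0\le k\le2n\). Let \(P_k\) be the diagonal operator on \(Y=\Rad_m(L^p(\Omega';X))\) with entries \(\E_{\mathscr G_{kt_j}}\), \(1\le j\le m\). Then
\[
 \|P_k\|\le\s,\qquad P_kP_l=P_{\max\{k,l\}}.
\]
For \(y\in Y\) and \(0\le k<n\), put \(x_k=(P_{2k}-P_{2k+1})y\). The operator \(I-P_{2l}\) fixes \(x_k\) if \(k<l\) and annihilates it if \(k\ge l\). So \((x_k)\) satisfies the condition in \ref{C} with \(K=1+\s\).

All the spaces \(Y\) are finitely representable in \(L^2(0,1;L^p(0,1;X))\), which is superreflexive by \ref{B}. Thus \ref{C} holds in \(Y\) with \(r>1\) and \(C\) depending only on \(p\) and \(X\), and
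\[
 \Bigl\|\frac1{2n}\sum_{k=0}^{n-1}(P_{2k}-P_{2k+1})y\Bigr\|\le C\s\,n^{1/r-1}\|y\|.
\]
Choose \(n\) with \(C\s n^{1/r-1}\le\frac12\). Lemma~\ref{lem:Rota} now gives the claim.
\end{proof}

\subsection{An explicit angle for UMD spaces}

The following argument uses none of \ref{A}--\ref{C}. The \(H^\infty\)-calculus is understood as in \cite[Chapter~10]{HNVW2}.

\begin{theorem}[\(H^\infty\)-calculus of angle less than \(\pi/2\)]\label{thm:UMD}
Let \(X\) be a UMD space and let \(\arccos(1/\beta_{p,X})<\rho<\pi/2\). Then assertion {\rm(2)} of Theorem~\ref{thm:main} holds with this \(\rho\). For every symmetric contraction semigroup, \(A\) has a bounded \(H^\infty(\Sigma_\rho)\)-calculus on \(L^p(\Omega;X)\), and has maximal \(L^q\)-regularity for \(1<q<\infty\).
\end{theorem}

\begin{proof}
Write \(\beta=\beta_{p,X}\) and let \(|\arg\lambda|\ge\rho\). The total variation of \(s\mapsto e^{-s\lambda}\) on \((0,\infty)\) is \(|\lambda|/\operatorname{Re}\lambda>\beta\) if \(\operatorname{Re}\lambda>0\), and is infinite otherwise. After replacing \(\lambda\) by a small positive multiple, we can therefore find an integer \(N\) and unimodular \(a_k\) such that
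\[
 Q(x)=\sum_{k=1}^{N-1}a_k(x^k-x^{k+1})\qquad\text{satisfies}\quad Q(e^{-\lambda})>\beta.
\]
Fix \(t>0\) and put \(Q_j=Q(T_{tN^j})\). This operator involves only increments of \(T\) within \([tN^j,tN^{j+1}]\), and these intervals do not overlap. Lemma~\ref{lem:Rota} with \(m=1\) thus gives \(\|\sum_j\eta_jQ_j\|\le\beta\) for all finite sums with \(|\eta_j|=1\). Let \((\eta_j)\) be a second, independent Steinhaus sequence. The identity
\[
 \sum_j\varepsilon_jQ_jf_j=\E_\eta\Bigl(\sum_i\overline{\eta_i}Q_i\Bigr)\Bigl(\sum_j\eta_j\varepsilon_jf_j\Bigr)
\]
shows that \(\cR(\{Q_j:j\in\mathbb Z\})\le\beta\). Lemma~\ref{lem:ray} and compactness prove the first assertion.

By the Hieber--Pr\"uss theorem \cite{HP}, in the form given in \cite[proof of Theorem~4]{Xu}, \(A\) has a bounded \(H^\infty(\Sigma_\sigma)\)-calculus for every \(\sigma>\pi/2\). By \cite[Proposition~5.1]{KW}, an \(R\)-sectorial operator with a bounded \(H^\infty\)-calculus has one for every angle larger than \(\omega_R(A)\). Finally, \(\omega_R(A)<\pi/2\) implies maximal regularity on UMD spaces \cite{Weis}.
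\end{proof}

This bound on the angle is not optimal in general; compare \cite{CD} for \(X=\mathbb C\).

\section{The optimal angle}\label{sec:angle}

We now consider the four families of \cite{vN}:
\begin{itemize}
\item the Walsh number operators \(W=(W_d)\) on \(L^p(\{-1,1\}^d;X)\);
\item the Ornstein--Uhlenbeck operators \(\mathcal N=(\mathcal N_d)\) on \(L^p(\gamma_d;X)\);
\item the operators \(\mathcal L_d=-\Delta\) and \(\mathcal P_d=\sqrt{-\Delta}\) on \(L^p(\mathbb R^d;X)\).
\end{itemize}
The first two multiply Walsh monomials, respectively Hermite polynomials, by their degree. The proofs of (iv) and (v) in \cite[Section~4]{vN} show, for spaces with the Stein property, that
\begin{equation}\label{eq:transfer}
 \omega_R(\mathcal L)\le\omega_R(\mathcal N)\le\omega_R(W).
\end{equation}

\begin{theorem}[Equality of the dimension-free angles]\label{thm:angle}
If \(X\) has the Stein property, then \(\omega_R(B)=\omega(B)\) for each of the four families \(B\). Moreover,
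\[
 2\,\omega(\mathcal P)=\omega(\mathcal L)=\omega(\mathcal N)\le\omega(W)<\pi/2.
\]
\end{theorem}

\subsection{Randomised decoupling}

We use the symmetrised filtration familiar from the decoupling of tangent sequences in UMD spaces \cite[Section~4.4]{HNVW1}. In the presence of external randomisation, the Stein property is enough.

\begin{lemma}\label{lem:decouple}
Let \(\Omega=\Omega_0\times\dots\times\Omega_{m+1}\) be a product of probability spaces, and let \(E_j\) integrate out the variables \(x_i\) with \(i>j\). For \(1\le j\le m\), let \(U_j\) be an operator on \(L^p(\Omega_j)\) with \(U_j\one=\one\). If \(U_1\otimes\dots\otimes U_m\) has norm at most \(M\) on \(L^p(\Omega_1\times\dots\times\Omega_m;X)\), then on \(L^p(\Omega;X)\)
\[
 \cR\bigl(\{U_jE_j:1\le j\le m\}\bigr)\le\s(2\s+1)^2M.
\]
\end{lemma}

\begin{proof}
Let \(x'\) be an independent copy of \(x\in\Omega\). For a function \(g_j\) of \(x_0,\dots,x_j\), put \(g_j^\sharp=g_j(x_0,\dots,x_{j-1},x_j')\). Let \(\mathscr H_j\) consist of the events which depend only on \((x_i,x_i')_{i\le j}\) and are invariant under the exchange of \(x_j\) and \(x_j'\). These \(\sigma\)-algebras increase with \(j\), and \(2\E_{\mathscr H_j}-I\) interchanges \(g_j\) and \(g_j^\sharp\). Hence the norms of \(\sum\varepsilon_jg_j\) and \(\sum\varepsilon_jg_j^\sharp\) agree up to the factor \(2\s+1\).

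Let \(U=U_1\otimes\dots\otimes U_m\) act in the variables \(x_1',\dots,x_m'\). Then \(Ug_j^\sharp=(U_jg_j)^\sharp\) for all \(j\). It follows that
\[
 \Bigl\|\sum_j\varepsilon_jU_jg_j\Bigr\|\le(2\s+1)^2M\Bigl\|\sum_j\varepsilon_jg_j\Bigr\|.
\]
Take \(g_j=E_jf_j\) and apply Stein's inequality once more.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:angle}}

\begin{proof}
All the angles are less than \(\pi/2\) by Theorem~\ref{thm:main}. First let \(B\) be \(W\) or \(\mathcal N\). Let \(\Lambda_d(\zeta)\) multiply terms of degree \(k\) by \((1-\zeta)^k\), so that \(e^{-zB_d}=\Lambda_d(1-e^{-z})\). Fix \(0<\theta'<\theta<\pi/2-\omega(B)\) and put
\[
 O=\{1-e^{-z}:z\in\Sigma_\theta\}\cup\{1\}.
\]
This set is open, since \(\Sigma_\theta\) contains a horizontal half-strip of height \(2\pi\). On \(O\) the functions \(\Lambda_d\) are holomorphic and bounded in norm by a constant \(M\) independent of \(d\).

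\smallskip
\emph{Step 1: Geometric sequences.} We show that for \(\zeta\in O\), \(0<\kappa<1\) and \(0<\delta\le1\),
\begin{equation}\label{eq:geometric}
 \cR\bigl(\{\Lambda_d(\zeta_j):j\ge1\}\bigr)\le M':=\s(2\s+1)^2M,\qquad
 \zeta_j:=\delta\kappa^{j-1}\bigl(\kappa+(1-\kappa)\zeta\bigr).
\end{equation}
Fix \(m\). Put \(\tau_0=1-\delta\), \(\tau_j=\delta\kappa^{j-1}(1-\kappa)\) for \(1\le j\le m\), and \(\tau_{m+1}=\delta\kappa^m\). These numbers sum to one, and
\[
 1-\zeta_j=\tau_0+\dots+\tau_{j-1}+(1-\zeta)\tau_j,\qquad1\le j\le m.
\]
Let \(x_0,\dots,x_{m+1}\) be independent uniform sign vectors, respectively standard Gaussian vectors, of dimension \(d\). In the Gaussian case put \(y=\sum_l\sqrt{\tau_l}\,x_l\). In the Walsh case put \(y(i)=x_{\nu_i}(i)\), where \(\nu_1,\dots,\nu_d\) are further independent variables with \(\mathbb P(\nu_i=l)=\tau_l\), which we include in \(\Omega_0\). In both cases \(y\) has the law of \(x_0\).

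Let \(U_j\) be \(\Lambda_d(\zeta)\) acting in \(x_j\). We claim that
\begin{equation}\label{eq:compress}
 \E\bigl(U_jE_j[f(y)]\bigm|y\bigr)=(\Lambda_d(\zeta_j)f)(y).
\end{equation}
All operations factor over the \(d\) coordinates, so we may take \(d=1\). In the Walsh case, \(U_jE_jy=(\one_{\{\nu_1<j\}}+(1-\zeta)\one_{\{\nu_1=j\}})y\), and \(\nu_1\) is independent of \(y\).

In the Gaussian case we test on the Hermite generating function \(f_s(y)=e^{sy-s^2/2}\), which satisfies \(\Lambda_1(\zeta)f_s=f_{(1-\zeta)s}\). We have \(f_s(y)=\prod_lf_{s\sqrt{\tau_l}}(x_l)\). The operator \(U_jE_j\) multiplies the \(l\)th parameter by \(1\), \(1-\zeta\) or \(0\), according as \(l<j\), \(l=j\) or \(l>j\). Finally, \(\E(\prod_lf_{a_l}(x_l)\,|\,y)=f_a(y)\) with \(a=\sum_la_l\sqrt{\tau_l}\). This proves \eqref{eq:compress}.

Since \(U_1\otimes\dots\otimes U_m=\Lambda_{md}(\zeta)\), Lemma~\ref{lem:decouple} and \eqref{eq:compress} give \eqref{eq:geometric}.

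\smallskip
\emph{Step 2: The full sector.} There is a compact set \(K\subseteq O\) such that
\[
 \{1-e^{-z}:z\in\Sigma_{\theta'}\}\subseteq(0,1]\cdot K.
\]
Indeed, for \(\theta'<\theta''<\theta\) and small \(r\), the arc \(\{re^{i\phi}:|\phi|\le\theta''\}\) lies in \(O\) and accounts for all sufficiently small \(z\). The remaining values of \(1-e^{-z}\) form a relatively compact subset of \(O\).

Choose \(\kappa>0\) so small that \(K\subseteq\kappa+(1-\kappa)O\). Cover the compact set \([\kappa,1]\cdot K\) by finitely many discs \(D\) such that the closed concentric disc of twice the radius lies in one of the open sets \(\delta(\kappa+(1-\kappa)O)\), \(\kappa\le\delta\le1\). Cauchy's formula on the larger circle and \eqref{eq:geometric} give
\[
 \cR\bigl(\{\Lambda_d(\kappa^j\xi):j\ge0,\ \xi\in D\}\bigr)\le2M'.
\]
These finitely many families contain all \(e^{-zB_d}\) with \(z\in\Sigma_{\theta'}\). Hence \(\omega_R(B)\le\omega(B)\). The reverse inequality is trivial.

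\smallskip
\emph{Step 3: The Laplacian.} By \eqref{eq:transfer} and Step~2, \(\omega(\mathcal L)\le\omega_R(\mathcal L)\le\omega(\mathcal N)\). To close this chain, fix \(z\) with \(\operatorname{Re}z>0\) and suppose that \(\|e^{-z\mathcal L_d}\|\le M\) for all \(d\). By periodisation \cite[Proposition~5.7.1]{HNVW1}, the heat operators at time \(z\) on the tori \((\mathbb R/2\pi\mathbb Z)^d\) obey the same bound. We now adapt the central limit argument of \cite[Lemma~7.1]{vN-OU}.

On the \(n\)-dimensional torus, put \(\xi_i=\sqrt2\cos\vartheta_i\) and \(G_n=n^{-1/2}\sum_i\xi_i\). Define \(\Phi_{k,n}\) by
\[
 \sum_k\Phi_{k,n}\frac{s^k}{k!}=\prod_{i=1}^n\Bigl(1+\frac{s\xi_i}{\sqrt n}\Bigr)=\exp\Bigl(sG_n-\frac{s^2}{2n}\sum_i\xi_i^2+O(n^{-1/2})\Bigr),\qquad|s|\le1.
\]
Then \(-\Delta\Phi_{k,n}=k\Phi_{k,n}\). Cauchy's formula, the central limit theorem and the law of large numbers show that the \(\Phi_{k,n}\) converge jointly in law to the Hermite polynomials \(H_k\) of a standard Gaussian variable. All their moments stay bounded, because \(|\Phi_{k,n}|\le C_ke^{|G_n|}\). Taking products over \(d\) disjoint blocks of variables and letting \(n\to\infty\), we obtain
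\[
 \Bigl\|\sum_\alpha e^{-z|\alpha|}H_\alpha x_\alpha\Bigr\|_{L^p(\gamma_d;X)}\le M\Bigl\|\sum_\alpha H_\alpha x_\alpha\Bigr\|_{L^p(\gamma_d;X)}
\]
for finite sums. Thus \(\omega(\mathcal N)\le\omega(\mathcal L)\).

\smallskip
\emph{Step 4: The Poisson operator.} In each fixed dimension, \(\mathcal L_d\) and \(\mathcal P_d\) are sectorial of angle zero, and
\[
 2R_{\mathcal L_d}(\lambda^2)=R_{\mathcal P_d}(\lambda)+R_{\mathcal P_d}(-\lambda),\qquad0<|\arg\lambda|\le\pi/2.
\]
By Theorem~\ref{thm:main}, \(R_{\mathcal P_d}\) is uniformly \(R\)-bounded on \(\{\lambda\ne0:\operatorname{Re}\lambda\le0\}\). Hence \(\omega(\mathcal L)=2\omega(\mathcal P)\) and \(\omega_R(\mathcal L)=2\omega_R(\mathcal P)\).
\end{proof}

Pisier \cite{Pisier} proved analyticity for symmetric convolution semigroups on abelian groups. In this class the Walsh family is extremal.

\begin{corollary}[Convolution semigroups]
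Let \(X\) have the Stein property and let \(\rho>\omega(W)\). Then {\rm(2)} of Theorem~\ref{thm:main} holds with this \(\rho\) for the class of convolution semigroups of symmetric probability measures on second countable locally compact abelian groups. It fails for this class if \(\rho<\omega(W)\).
\end{corollary}

\begin{proof}
The Walsh semigroups belong to the class, which proves the last assertion. Let \(T\) be such a semigroup on \(G\), and let \(g_1,\dots,g_d\in G\). With \(\sigma\) uniform on \(\{0,1\}^d\), the maps
\[
 Jf(x,\sigma)=f\Bigl(x+\sum_i\sigma_ig_i\Bigr),\qquad J'F(x)=\E_\sigma F\Bigl(x-\sum_i\sigma_ig_i,\sigma\Bigr)
\]
are contractive for the \(X\)-valued \(L^p\)-norms. If the Walsh multiplier \(\Lambda_d(\zeta)\) acts in \(\sigma\), and \(\tau_g\) denotes translation by \(g\), then
\[
 J'\Lambda_d(\zeta)J=\prod_{i=1}^d\Bigl(I-\frac\zeta4(2I-\tau_{g_i}-\tau_{-g_i})\Bigr).
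\]
Take \(d=2n^2\) and \(\zeta=1-e^{-z/n}\), and average over independent \(g_i\) whose law is the kernel of \(T_{1/n}\). For \(\theta<\pi/2-\omega(W)\), Theorem~\ref{thm:angle}, Fubini's theorem and the Kahane--Khintchine inequalities show that the operators
\[
 \Bigl(I-\tfrac12(1-e^{-z/n})(I-T_{1/n})\Bigr)^{2n^2},\qquad z\in\Sigma_\theta,
\]
are \(R\)-bounded, uniformly in \(n\) and \(T\). By the spectral theorem they converge strongly on \(L^2(G)\) to \(e^{-zA}\). Testing on simple functions and using Fatou's lemma along a subsequence, we obtain the same \(R\)-bound for \(\{e^{-zA}:z\in\Sigma_\theta\}\).
\end{proof}

\subsection{Individual semigroups}

Theorem~\ref{thm:angle} has no analogue for a single semigroup.

\begin{proposition}\label{prop:individual}
There is a symmetric Markov semigroup on a probability space \(\Omega\) such that \(\omega(A)=0<\omega_R(A)\) on \(L^2(\Omega;\ell^q)\) for all \(1<q<2\).
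\end{proposition}

\begin{proof}
On \(\mathbb N=\{0,1,\dots\}\), with the measure \(\mu(n)=3\cdot4^{-n-1}\), consider the self-adjoint Markov operator
\[
 Pf(n)=\tfrac15f(n+1)+\tfrac45f(\max\{n-1,0\}),
\]
and put \(B=I-P\). On \(\Omega=\prod_{j\ge1}(\mathbb N,\mu)\), let \(A=\sum_j2^{-j}B_j\), where \(B_j\) is \(B\) acting in the \(j\)th variable.

For any \(X\), the map \(f\mapsto h\), \(h(n)=2^{-n}(f(n+1)-f(n))\), is an isomorphism from the mean zero subspace of \(L^2(\mu;X)\) onto \(\ell^2(\mathbb N;X)\); surjectivity follows by summation and Young's inequality. It transforms \(P\) into the operator \(h\mapsto\frac25(h(\cdot+1)+h(\cdot-1))\), with \(h(-1)=0\). By odd reflection about \(-1\) and Wiener's lemma, this operator has spectrum in \([-\frac45,\frac45]\). So for \(\theta<\pi/2\) there are \(c,C>0\) with
\[
 \|e^{-zB}\|_{L^2(\mu;X)\to L^2(\mu;X)}\le\min\{e^{2|z|},\,1+Ce^{-c|z|}\},\qquad z\in\Sigma_\theta.
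\]
Hence \(\prod_j\|e^{-z2^{-j}B}\|\) is bounded on \(\Sigma_\theta\), and \(\omega(A)=0\).

Suppose that \(\omega_R(A)=0\) on \(L^2(\Omega;\ell^q)\). Apply the \(R\)-bound of the operators \(e^{-z2^jA}\) to \(f_j(x)=h(x_j)e_j\), \(1\le j\le m\), where \(h\) is bounded and \((e_j)\) is the unit vector basis. Dividing by \(m^{1/q}\) and using the law of large numbers, we get
\[
 \|e^{-zB}h\|_{L^q(\mu)}\le C_\theta\|h\|_{L^q(\mu)},\qquad z\in\Sigma_\theta,\quad\theta<\pi/2.
\]
Thus all eigenvalues of \(B\) on \(L^q(\mu)\) are real. Now take \(w=is\) with \(2<s<4^{1/q}\), and \(v=4/w\). The function
\[
 n\mapsto\frac{w^{n+1}}{w-1}-\frac{v^{n+1}}{v-1}
\]
belongs to \(L^q(\mu)\) and is an eigenfunction of \(P\) with the non-real eigenvalue \((w+v)/5\). This is a contradiction.
\end{proof}

\section{\texorpdfstring{\(K\)}{K}-Convexity does not imply analyticity}\label{sec:Pisier}

Recall that a Banach space is \(K\)-convex if and only if it has type \(r\) for some \(r>1\) \cite{Pisier}.

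\begin{theorem}[Failure of Pisier's conjecture]\label{thm:Pisier}
For every \(1<r<2\) there are a reflexive Banach space \(X\) of type \(r\) and a convolution semigroup \(T\) of symmetric probability measures on a compact group \(\Omega\) with the following property. For every \(1<p<\infty\), the map \(t\mapsto T_t\) is discontinuous at \(t=1\) in the operator norm of \(L^p(\Omega;X)\). In particular, \(T\) is not analytic on \(L^p(\Omega;X)\).
\end{theorem}

The random walk on a graph of large girth moves at linear speed for a long time. We construct a space in which this motion can be detected, by factoring truncations of the kernels \(z^{d(x,y)}\), \(|z|=1\), through it. The atomic norms and the splitting of random sums below are modelled on the non-reflexive spaces of Pisier and Xu \cite{PX}, with forests in place of intervals. They are effective only for functions with small support, and an \(\ell^q\)-norm takes over for the others.

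\subsection{Atoms on a graph of large girth}

Fix an integer \(J\) with \(3/J<1/r-1/2\). Constants \(C_J\) depend only on \(J\). Let \(k\ge49\) be an integer, to be chosen in terms of \(J\) only, and put
\[
 \gamma=k^{1/J},\qquad b=48k,\qquad q=2J.
\]
We assume that \(\gamma\ge2\). Since \(b^{1/q}<\gamma\), for each integer \(L\ge1\) we can choose \(M\) with
\begin{equation}\label{eq:M}
 (b^M2^L)^{1/q}\le\gamma^M.
\end{equation}
We then choose a finite \(3\)-regular Cayley graph \(G_L\) of girth greater than \(kb^M2^L\). This is possible because \(\mathbb Z_2*\mathbb Z_2*\mathbb Z_2\) is residually finite.

An oriented edge \(e\) of \(G_L\) runs from \(e^-\) to \(e^+\). Write \(e'\to e\) if \((e')^+=e^-\) and \(e'\) is not the reverse of \(e\). Let \(H=\ell^2_L\), and let \(S\) be the forward shift on \(H\), so that \(\|S\|\le1\) and \(S^L=0\). On the space \(\mathcal U\) of \(H\)-valued functions on the oriented edges, define
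\[
 Du(e)=u(e)-S\sum_{e'\to e}u(e').
\]
Since \((I-D)^L=0\), we have \(D^{-1}=\sum_{j<L}(I-D)^j\). Hence \(u\) is supported on the edges that can be reached from \(\supp Du\) in fewer than \(L\) steps. There are at most \(2^L\#\supp Du\) of these.

We write \(\|u\|_\infty\) and \(\|u\|_q\) for the norms of \(u\) in \(\ell^\infty(H)\) and \(\ell^q(H)\). Call \(u\) an \emph{\(n\)-atom} if \(\|u\|_\infty\le1\) and \(\#\supp Du\le n\). As the girth exceeds \(2L\), the function \(D^{-1}(\one_{\{e\}}h)\) is a \(1\)-atom whenever \(\|h\|\le1\). So for \(n\ge1\) the \(n\)-atoms form a compact balanced set which spans \(\mathcal U\). Their convex hull is the unit ball of a norm \(|\cdot|_n\), and
\begin{equation}\label{eq:atoms}
 \|u\|_\infty\le|u|_n,\qquad\|u\|_q\le(n2^L)^{1/q}|u|_n.
\end{equation}

\begin{lemma}[Cutting]\label{lem:cut}
Let \(Z\) be a set of at most \(n\) oriented edges, where \(n\le kb^M\). There are at most \(8n\) disjoint sets \(P\) of oriented edges, and subsets \(\partial P\subseteq P\) with at most three elements, such that every \(u\) with \(\supp Du\subseteq Z\) satisfies
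\[
 u=\sum_P\one_Pu,\qquad\#\supp D(\one_Pu)\le6,\qquad\|\one_Pu\|_\infty\le\sum_{e\in\partial P}\|u(e)\|.
\]
\end{lemma}

\begin{proof}
Let \(F\) be the unoriented graph formed by the edges that can be reached from \(Z\) in fewer than \(L\) steps. Its number of edges is less than the girth, so it is a forest, and \(u\) vanishes off \(F\).

Let \(F_0\) be the union of the edges of \(Z\) and all paths in \(F\) between them. In a component of \(F_0\) with more than one edge, distinct leaves lie on distinct edges of \(Z\). Hence \(F_0\) has at most \(n\) vertices of degree three. Let \(C\) consist of the edges of \(Z\) and the edges at these vertices, regarded as unoriented. Then \(\#C\le4n\).

Delete the edges of \(C\) from \(F\), keeping all vertices, and let \(K\) run through the vertex sets of the resulting components. Each \(K\) meets an edge of \(C\), so there are at most \(8n\) of them. If \(K\) meets three edges of \(C\), then the subtree of \(F_0\) spanned by these edges has a vertex of degree three in \(K\). All edges at that vertex belong to \(C\), so \(K\) is a singleton. In every case, therefore, \(K\) meets at most three edges of \(C\).

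Put \(P=\{e:e^+\in K\}\), and let \(\partial P\) consist of those \(e\in P\) whose underlying edge is in \(C\). The first assertion is clear. For the second, note that
\[
 D(\one_Pu)(e)=\one_K(e^-)Du(e)+\bigl(\one_K(e^+)-\one_K(e^-)\bigr)u(e).
\]
This vanishes unless \(e\) is an orientation of an edge of \(C\) which meets \(K\).

Finally, let \(e\in P\setminus\partial P\). Either \(e\) lies outside \(F\) and \(u(e)=0\), or both ends of \(e\) lie in \(K\) and \(u(e)=S\sum_{e'\to e}u(e')\), with all \(e'\) in \(P\). Iterating this in the finite forest \(F\) expresses \(u(e)\) as a sum of terms \(S^ju(e')\) with distinct \(e'\in\partial P\). This proves the third assertion.
\end{proof}

\begin{lemma}[Splitting of random sums]\label{lem:split}
Let \(0\le m<M\), let \(u_1,\dots,u_k\in\mathcal U\), and put \(\sigma^2=\sum_i|u_i|_{b^m}^2\). Then \(\sum_i\varepsilon_iu_i=U^++U^-\), where
\[
 \E|U^+|_{b^{m+1}}^2\le(\gamma^2+C_J)\sigma^2,
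\]
and where \(U^-=0\) if \(m<J\), while \(|U^-|_{b^{m-J}}^2\le k\sigma^2\) if \(m\ge J\).
\end{lemma}

\begin{proof}
Put \(a_i=|u_i|_{b^m}\). The tuple \((u_i)\) is a convex combination of tuples \((a_iv_i)\) in which each \(v_i\) is a \(b^m\)-atom. By convexity we may assume that \(u_i=a_iv_i\). Put \(U=\sum_i\varepsilon_iu_i\). Then \(\|U\|_\infty\le\sqrt k\,\sigma\), and \(\E\|U(e)\|^2\le\sigma^2\) for each \(e\).

Apply Lemma~\ref{lem:cut} to \(Z=\bigcup_i\supp Du_i\) with \(n=kb^m\). Call a set \(P\) \emph{bad} if \(\|\one_PU\|_\infty>\gamma\sigma\). In that case \(\|U(e)\|>\gamma\sigma/3\) for some \(e\in\partial P\). The Kahane--Khintchine inequality with exponent \(J(J+2)\) shows that this has probability at most \(C_Jk^{-J-2}\). By Markov's inequality, the number \(\nu\) of bad sets satisfies
\[
 \mathbb P(6\nu>b^{m-J})\le48k\,b^J\cdot C_Jk^{-J-2}=48^{J+1}C_J/k.
\]

If \(6\nu\le b^{m-J}\), let \(U^-\) be the sum of \(\one_PU\) over the bad sets and let \(U^+\) be the sum over the others. Then \(U^-=0\) if \(m<J\), and otherwise \(U^-\) is \(\sqrt k\,\sigma\) times a \(b^{m-J}\)-atom. Since \(6\cdot8kb^m=b^{m+1}\), the function \(U^+\) is \(\gamma\sigma\) times a \(b^{m+1}\)-atom.

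If \(6\nu>b^{m-J}\), put \(U^-=0\) and \(U^+=U\). Then \(|U^+|_{b^{m+1}}^2\le k\sigma^2\). Taking expectations completes the proof.
\end{proof}

\subsection{The type estimate}

Let \(X_L\) be the space \(\mathcal U\) with the norm
\[
 \|u\|^2=\min\Bigl\{\sum_{m=0}^M\gamma^{2m}|u^m|_{b^m}^2+\|w\|_q^2:\ u=\sum_{m=0}^Mu^m+w\Bigr\}.
\]
Every \(1\)-atom has norm at most one. By \eqref{eq:atoms} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:sup}
 \|u\|_\infty\le2\|u\|.
\end{equation}

\begin{proposition}\label{prop:type}
If \(k\) is large enough in terms of \(J\), then \(X=(\bigoplus_{L\ge1}X_L)_{\ell^2}\) has type \(r\).
\end{proposition}

\begin{proof}
Let \(u_1,\dots,u_k\in X_L\) satisfy \(\sum_i\|u_i\|^2=1\), and take optimal decompositions \(u_i=\sum_mu_i^m+w_i\). With \(\sigma_m^2=\sum_i|u_i^m|_{b^m}^2\) we have \(\sum_m\gamma^{2m}\sigma_m^2\le1\). Applying Lemma~\ref{lem:split} at each level \(m<M\) gives
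\[
 \sum_i\varepsilon_iu_i=\sum_{m<M}U_m^++\sum_{J\le m<M}U_m^-+\sum_i\varepsilon_i(u_i^M+w_i).
\]
In the definition of the norm we place \(U_m^+\) at level \(m+1\) and \(U_m^-\) at level \(m-J\). This yields
\[
 \E\Bigl\|\sum_mU_m^+\Bigr\|^2\le\gamma^2(\gamma^2+C_J),\qquad\Bigl\|\sum_mU_m^-\Bigr\|^2\le\gamma^{-2J}k\le1.
\]
By \eqref{eq:M} and \eqref{eq:atoms}, \(\|u_i^M+w_i\|_q\le\sqrt2\,\|u_i\|\). The space \(\ell^q(H)\) has type \(2\) with a constant depending only on \(q\), so the norm of the third sum has second moment at most \(C_J\).

Let \(\alpha_n\) be the least constant such that \(\E\|\sum_{i\le n}\varepsilon_ix_i\|^2\le\alpha_n^2\sum_{i\le n}\|x_i\|^2\) in \(X\). The estimates above are uniform in \(L\) and pass to the \(\ell^2\)-sum. Hence \(\alpha_k\le C_Jk^{2/J}\), and we fix \(k\) so that \(\alpha_k\le k^{3/J}\).

The sequence \((\alpha_n)\) is non-decreasing, and randomising in blocks gives \(\alpha_{mn}\le\alpha_m\alpha_n\). Therefore \(\alpha_n\le(kn)^{3/J}\). Now let \(\sum_i\|x_i\|^r\le1\), with the norms in decreasing order, so that \(\|x_i\|\le i^{-1/r}\). The part of \(\sum_i\varepsilon_ix_i\) with \(2^j\le i<2^{j+1}\) has \(L^2\)-norm at most \(k^{3/J}2^{j(3/J+1/2-1/r)}\). This is summable in \(j\).
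\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:Pisier}]
Take the space \(X\) of Proposition~\ref{prop:type}. It is reflexive, being an \(\ell^2\)-sum of finite-dimensional spaces. Let \(A_L=I-P_L\), where \(P_L\) averages over the three neighbours in \(G_L\), and give \(G_L\) its uniform probability measure.

\smallskip
\emph{Step 1: Test functions.} For \(|z|=1\), let \(h=L^{-1/2}(z^{-j})_{j=1}^L\in H\). Then \((S^nh|h)=z^n(1-n/L)_+\). For vertices \(x,y\), define \(f(x)\in X_L\) and \(g(y)\in X_L^*\) by
\[
 f(x)=\sum_{e^-=x}D^{-1}(\one_{\{e\}}h),\qquad\langle u,g(y)\rangle=\sum_{e^+=y}(u(e)|h).
\]
We have \(\|f(x)\|\le3\), and \(\|g(y)\|\le6\) by \eqref{eq:sup}. The function \(f(x)\) takes the value \(S^{n-1}h\) on the \(n\)th edge of each non-backtracking path from \(x\), for \(n\le L\), and vanishes elsewhere. Hence \(\langle f(x),g(y)\rangle=\varphi_L(d(x,y))\), where \(d\) is the graph distance and
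\[
 \varphi_L(0)=0,\qquad\varphi_L(n)=z^{n-1}\Bigl(1-\frac{n-1}L\Bigr)_+\quad(n\ge1).
\]

\smallskip
\emph{Step 2: Oscillation.} Let \(d_t\) be the distance from its starting point of the simple random walk, with jump rate one, on the \(3\)-regular tree. The walk on \(G_L\) is the image of this walk under the covering map, and the two distances agree as long as at most \(L\) jumps have occurred. For fixed \(t\) and \(z\) it follows that
\[
 \lim_{L\to\infty}\int_{G_L}\langle e^{-tA_L}f,g\rangle=\psi(t,z):=\E\bigl(z^{d_t-1}\one_{\{d_t\ge1\}}\bigr).
\]
By the law of large numbers, \(d_t/t\to1/3\) almost surely. Fix an integer \(N\ge1\) and put \(z_t=e^{3\pi iN/t}\). As \(t\to\infty\),
\[
 \psi(t,z_t)\to(-1)^N,\qquad\psi\bigl((1+1/N)t,z_t\bigr)\to(-1)^{N+1}.
\]
Choose first \(t_N\) and then \(L_N\) so large that the two corresponding integrals differ by at least one in modulus. The bounds on \(f\) and \(g\) give, for every \(p\),
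\begin{equation}\label{eq:jump}
 \bigl\|e^{-t_NA_{L_N}}-e^{-(1+1/N)t_NA_{L_N}}\bigr\|\ge\frac1{18}\qquad\text{on }L^p(G_{L_N};X).
\end{equation}

\smallskip
\emph{Step 3: A single semigroup.} On the compact group \(\Omega=\prod_NG_{L_N}\), put
\[
 T_t=\bigotimes_{N\ge1}\exp(-t\,t_NA_{L_N}).
\]
This is a convolution semigroup of symmetric probability measures. It is strongly continuous because functions of finitely many coordinates are dense. Restricting it to functions of the \(N\)th coordinate and using \eqref{eq:jump}, we obtain \(\|T_1-T_{1+1/N}\|\ge1/18\) on \(L^p(\Omega;X)\) for all \(N\).
\end{proof}

\section*{AI disclosure statement}

This paper was written by Claude, an AI system made by Anthropic. It has not been independently refereed.

\begin{thebibliography}{99}

\bibitem{Arhancet}
C.~Arhancet, \emph{On a conjecture of Pisier on the analyticity of semigroups}, Semigroup Forum \textbf{91} (2015), 450--462.

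\bibitem{CD}
A.~Carbonaro and O.~Dragi\v cevi\'c, \emph{Functional calculus for generators of symmetric contraction semigroups}, Duke Math. J. \textbf{166} (2017), 937--974.

\bibitem{Fackler}
S.~Fackler, \emph{Regularity of semigroups via the asymptotic behaviour at zero}, Semigroup Forum \textbf{87} (2013), 1--17.

\bibitem{He}
D.~He, \emph{Holomorphic calculus on \(L^p(\ell^q)\) with optimal angle}, preprint, 2026, arXiv:2611.07430.

\bibitem{HP}
M.~Hieber and J.~Pr\"uss, \emph{Functional calculi for linear operators in vector-valued \(L^p\)-spaces via the transference principle}, Adv. Differential Equations \textbf{3} (1998), 847--872.

\bibitem{Hytonen}
T.P.~Hyt\"onen, \emph{Littlewood--Paley--Stein theory for semigroups in UMD spaces}, Rev. Mat. Iberoam. \textbf{23} (2007), 973--1009.

\bibitem{HLN}
T.P.~Hyt\"onen, S.~Li and A.~Naor, \emph{Quantitative affine approximation for UMD targets}, Discrete Anal. (2016), Paper No.~6.

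\bibitem{HNVW1}
T.P.~Hyt\"onen, J.M.A.M.~van Neerven, M.C.~Veraar and L.W.~Weis, \emph{Analysis in Banach Spaces, Volume I}, Springer, 2016.

\bibitem{HNVW2}
T.P.~Hyt\"onen, J.M.A.M.~van Neerven, M.C.~Veraar and L.W.~Weis, \emph{Analysis in Banach Spaces, Volume II}, Springer, 2017.

\bibitem{James}
R.C.~James, \emph{Super-reflexive spaces with bases}, Pacific J. Math. \textbf{41} (1972), 409--419.

\bibitem{KW}
N.J.~Kalton and L.W.~Weis, \emph{The \(H^\infty\)-calculus and sums of closed operators}, Math. Ann. \textbf{321} (2001), 319--345.

\bibitem{Kato}
T.~Kato, \emph{A characterization of holomorphic semigroups}, Proc. Amer. Math. Soc. \textbf{25} (1970), 495--498.

\bibitem{vN-OU}
J.M.A.M.~van Neerven, \emph{Dimension-free \(H^\infty\)-calculus of angle \(<\pi/2\) for UMD-valued Ornstein--Uhlenbeck operators}, preprint, 2026, arXiv:2609.04974.

\bibitem{vN}
J.M.A.M.~van Neerven, \emph{The vector-valued Stein inequality and dimension-free \(R\)-sectoriality}, preprint, 2026, arXiv:2611.12645.

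\bibitem{vN-SR}
J.M.A.M.~van Neerven, \emph{Bourgain's vector-valued Stein inequality implies superreflexivity}, preprint, 2026, arXiv:2611.21025.

\bibitem{vN-UMD}
J.M.A.M.~van Neerven, \emph{UMD spaces, UMD\(^+\) spaces, and Bourgain's vector-valued Stein inequality}, preprint, 2026, arXiv:2612.17125.

\bibitem{Pisier}
G.~Pisier, \emph{Holomorphic semigroups and the geometry of Banach spaces}, Ann. of Math. \textbf{115} (1982), 375--392.

\bibitem{PX}
G.~Pisier and Q.~Xu, \emph{Random series in the real interpolation spaces between the spaces \(v_p\)}, in: Geometrical Aspects of Functional Analysis (1985/86), Lecture Notes in Math. \textbf{1267}, Springer, 1987, 185--209.

\bibitem{Rota}
G.-C.~Rota, \emph{An ``Alternierende Verfahren'' for general positive operators}, Bull. Amer. Math. Soc. \textbf{68} (1962), 95--102.

\bibitem{Stein}
E.M.~Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Ann. of Math. Stud. \textbf{63}, Princeton Univ. Press, 1970.

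\bibitem{Weis}
L.W.~Weis, \emph{Operator-valued Fourier multiplier theorems and maximal \(L_p\)-regularity}, Math. Ann. \textbf{319} (2001), 735--758.

\bibitem{Xu}
Q.~Xu, \emph{\(H^\infty\) functional calculus and maximal inequalities for semigroups of contractions on vector-valued \(L_p\)-spaces}, Int. Math. Res. Not. IMRN (2015), 5715--5732; arXiv:1402.2344.

\end{thebibliography}
\end{document}
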